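\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbf{P}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\bS}{\mathsf{S}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vl}{{\vec\lambda}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{The local stable pairs theory of gerby curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Gromov-Witten/stable pairs correspondence for rank 2 bundles on gerbes over curves, where the stabilizer is any finite subgroup of $SL_2$. The correspondence is equivariant and relative. It holds for every genus, level, and gerbe. For the trivial group, it is the theorem of Okounkov and Pandharipande on local curves.
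\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Okounkov and Pandharipande \cite{OP} computed the Donaldson-Thomas theory of a rank 2 bundle over a curve, relative to fibers, and matched it with the Gromov-Witten theory computed in \cite{BP}. We extend their theorem to bundles with fiber $[\C^2/G]$, for every finite group $G\subset SL_2$.

For nonsingular 3-folds, the correspondence is now known much more widely \cite{MOOP,Pa}. For orbifolds, where the framework is that of \cite{BCY}, the closest earlier results concern cyclic groups. Ross and Zong \cite{RZ} treat Calabi-Yau local curves with cyclic stabilizer. Zhou \cite{Z} and Zhou and Zong \cite{ZZ} treat $[\C^2/\Z_n]\times\Pp$ relative to three fibers when one relative condition is a divisor, and in general assuming a generation conjecture of \cite{MO}.

Our focus is on non-abelian groups, for which the fiber is not toric. We impose no Calabi-Yau condition and no generation hypothesis, and the gerbe may have a nontrivial band.

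There are two limitations. First, we count stable pairs. For trivial $G$, their series is the reduced series of ideal sheaves \cite{MPT}; for other groups, we make no claim about ideal sheaves. Second, the stabilizer is not allowed to jump along the curve.

\subsection{Definitions}

\subsubsection{Gerby curves}\label{gerby}
Let $V=\C^2$, let $G\subset SL(V)$ be finite, let $\cS=[V/G]$, and let $S$ be the minimal resolution of $V/G$. If $G$ is cyclic, we take $G$ inside the diagonal torus $T$, which has weights $t_1,t_2$. Otherwise, $T$ is the group of scalars and $t_1=t_2$. Set $\hbar=t_1+t_2$.

Let $C$ be a nonsingular projective curve of genus $g$. A {\em gerby local curve} is the total space of a rank 2 bundle $N$ on a gerbe $\mathcal C\to C$ whose stabilizers act on the fibers as $G$ acts on $V$. For cyclic $G$ we assume, as in \cite{OP}, that $N=L_1\oplus L_2$, and the {\em level} is $(k_1,k_2)=(\deg L_1,\deg L_2)$. For non-abelian $G$, we set $k_1=k_2=\frac12\deg N$. Degrees are rational numbers measured on $C$, and $k=k_1+k_2$ is an integer.

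In the cyclic case, $N$ is determined by a $T/G$-torsor on $C$. In the non-abelian case, the normalizer of $G$ in $GL(V)$, modulo $G$, is $\C^*\times\Gamma$ with $\Gamma\subset\Sigma_3$. Then $N$ is determined by $\det N$ and a {\em monodromy} $\pi_1(C)\to\Gamma$.

\subsubsection{Roots}
Let $e^{2\pi i\theta_\gamma}$, with $0\le\theta_\gamma<1$, be the first eigenvalue of $\gamma\in G$. For non-abelian $G$ we choose $\theta_\gamma\le\frac12$.

The equivariant orbifold cohomology $H$ of $\cS$ is spanned by $1$ and the twisted sectors $1_\gamma$. We view $1_\gamma$ as the sum of a conjugacy class. The complex span $\fh$ of the twisted sectors then consists of the central elements $x=\sum_{\gamma\ne1}x_\gamma\gamma$. The pairing is
$$(1,1)=\frac1{|G|t_1t_2},\qquad (1,x)=0,\qquad (x,x')=\frac1{|G|}\sum_\gamma x_\gamma x'_{\gamma^{-1}}.$$

The representation ring $R(G)$ is an affine root lattice. Its simple roots are the irreducible representations $\rho$, and $\delta=\C G$. The $\rho$ other than the trivial representation $\rho_0$ span the finite root lattice, with Weyl group $W$. To $\alpha\in R(G)$ we attach the affine function
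$$\alpha(x)=\frac1{|G|}\Big(2\pi\dim\alpha+\sum_{\gamma\ne1}2\sin(\pi\theta_\gamma)\,\chi_\alpha(\gamma^{-1})\,x_\gamma\Big).$$
Our change of variables combines those of \cite{OP} and \cite{BG}:
\begin{equation}\label{cov}
-q=e^{iu},\qquad s_\rho=e^{i\rho(x)}\quad(\rho\ne\rho_0).
\end{equation}
Fractional powers are defined by these logarithms. If $\alpha=m\delta+\bar\alpha$ with $\bar\alpha$ in the finite root lattice, we write $\sq^\alpha=(-q)^ms^{\bar\alpha}$. In the presence of monodromy, $x$ and $s$ are taken to be monodromy invariant.

\subsubsection{Relative conditions}
Let $X$ be the Hilbert scheme of $G$-invariant subschemes $Z\subset V$ with $\cO_Z\cong\C G^{\oplus d}$. Tautological bundles are defined by $\cO_Z=\bigoplus\rho\otimes F_\rho$. For $d=1$ we have $X=S$. We identify $H$ with $H_T^*(S)$ by the isometry
$$1\mapsto1,\qquad \omega\mapsto i\sum_\rho(\partial_\omega\rho)\,c_1(F_\rho)\quad(\omega\in\fh).$$

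Let $\cF_d$ be the degree $d$ part of the Fock space generated by creation operators $p_m(\omega)$, for $m\ge1$ and $\omega\in H$. It is spanned by $H$-weighted partitions $\eta$ of $d$. The Nakajima basis, normalized as in \cite{MO}, identifies $\cF_d$ with the equivariant cohomology of $Y=\Hilb(S,d)$.

The varieties $X$ and $Y$ are Nakajima varieties which differ only in the stability condition \cite{Ku}, so their general deformations coincide. Specializing the diagonal gives a Lagrangian correspondence and an isometry
$$\Phi:H_T^*(X)\to H_T^*(Y)=\cF_d.$$
Hence $\cF_d$ supplies relative conditions for both maps and sheaves.

\subsubsection{Partition functions}
Fix $d\geq1$, distinct points of $C$, and relative conditions $\eta^1,\dots,\eta^r$ over them. The Gromov-Witten series is
$$\mathsf Z'_{GW}(N)_{\eta^1,\dots,\eta^r}=\sum_{h,m}\frac{u^{2h-2}}{m!}\big\langle x^m\,\big|\,\eta^1,\dots,\eta^r\big\rangle_{h,d}.$$
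The bracket integrates $e_T(-R\pi_*f^*N)$ over relative twisted stable maps to $\mathcal C$ \cite{AF}. The domain may be disconnected, but no connected component is collapsed. Contact orders are measured on $C$, and twisted markings are normalized as in \cite{Ts}.

On the sheaf side, we take stable pairs $\cO_N\to F$ with proper support whose push-forward to $\mathcal C$ has fiber $\C G^{\oplus d}$. On a finite cover, this push-forward is $\bigoplus\rho\otimes F_\rho$. Let $n_\rho$ be the degree of $F_\rho$, measured on $C$. Define
$$\mathsf Z_{PT}(N)_{\eta^1,\dots,\eta^r}=\sum_{n}q^{\chi(F)}\prod_{\rho\ne\rho_0}s_\rho^{\,n_\rho-n_{\rho_0}\dim\rho}\int_{[P_n]^{vir}}\prod_j\mathrm{ev}_j^*(\eta^j),$$
where $P_n$ is the relative moduli space and the integral is a $T$-equivariant residue.

These pairs are the twisted quasimaps from $C$ to $X$, with the same obstruction theory. See \cite{Di,Liu}; the general case follows by taking $G$-invariants. We use the relative theory of quasimaps of \cite{CKM,Ok}.

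\subsection{Degeneration}
Let $e=\sum_j(d-\ell(\eta^j))$, and put
$$\mathsf{GW}=(-1)^{d(1-g)}(-iu)^{d(2-2g+k)-e}\,\mathsf Z'_{GW},\qquad
\mathsf{PT}=q^{-d(1-g)}(-q)^{-dk/2}\,\mathsf Z_{PT}.$$
By the degeneration formulas \cite{AF,Ok}, both series glue by the intersection form of $\cF_d$, and levels add. The {\em cap} and the {\em tube} are $\Pp$ with one and two relative points. As in \cite{OP}, the level 0 tube is the identity, and each level 0 theory makes $\cF_d$ a commutative Frobenius algebra.

\subsection{GW/PT correspondence}
Let $G\subset SL_2$ be any finite group and $N$ any gerby local curve. The first result is rationality.

\begin{Theorem}\label{rat}
The series $\mathsf Z_{PT}(N)_{\eta^1,\dots,\eta^r}$ is a fractional monomial in $s$ times the expansion of a rational function of $q,s,t_1,t_2$.
\end{Theorem}

The second result is the correspondence.

\begin{Theorem}\label{main}
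Under \eqref{cov}, the following equality holds in the Laurent expansion at $(u,x)=(0,0)$:
$$(-iu)^{d(2-2g+k)-e}\,\mathsf Z'_{GW}(N)_{\eta^1,\dots,\eta^r}
=(-q)^{-\frac d2(2-2g+k)}\,\mathsf Z_{PT}(N)_{\eta^1,\dots,\eta^r}.$$
\end{Theorem}

The third result relates both theories to the Hilbert scheme.

\begin{Theorem}\label{hilb}
The level 0 Frobenius algebra of stable pairs is the small equivariant quantum cohomology of $X$.
\end{Theorem}

For trivial $G$, these are Theorems 2--4 of \cite{OP} in the language of stable pairs. From now on, $G$ is nontrivial.

\subsection{Method}
As in \cite{BP,OP}, we match the level 0 theories and then the Calabi-Yau caps.

In level 0, the divisor operators of both theories are reduced to those found on the resolution in \cite{Ma,MO}. For maps, this requires the crepant resolution correspondence for $\cS$ in all genera, whose genus 0 form was conjectured in \cite{BG}. It was proven in type $A$ in \cite{CCIT,JZ} and in type $D$ in \cite{Hu,BM}. The products at $x=0$ were matched in all types in \cite{LP}. Since we need type $E$, Section \ref{surf} includes a uniform proof for non-abelian groups.

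We then show that the divisors generate, by expanding their eigenvalues in shifted symmetric functions. Expansions of this kind were studied for the quantum KdV hierarchy in \cite{vIR}.

The caps are not evaluated directly. They satisfy the differential equation of shift operators \cite{MOOP,BMO}, and they are Lagrangian classes. These two properties determine them up to a scalar, which we find by counting curves through general points.

\section{The surface}\label{surf}

\subsection{Summary}
Let $\Omega^x$ be the cohomological field theory of $\cS$ shifted by $x\in\fh$. Let $\Omega^S$ be that of $S$, with Novikov variables $s$.

\begin{Proposition}\label{crc}
Under \eqref{cov}, $\Omega^S$ continues analytically to a neighborhood of $x=0$, where it equals $\Omega^x$.
\end{Proposition}

As in \cite{PT}, the proof is a comparison of $R$-matrices.

\subsection{$R$-matrices}\label{Rm}
Let $\star$ be a semisimple quantum product with normalized idempotents $e_\rho$ and canonical coordinates $\mathsf u_\rho$. Write $\nu_\rho=(e_\rho,1)$, and write $\omega_\rho$ for the eigenvalue of $\omega\star$ on $e_\rho$.

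By \cite{Gi,Te}, a cohomological field theory with this product is Givental's graph sum for a unique $R(z)=1+R_1z+\cdots$ satisfying $R^*(-z)R(z)=1$. The vectors $R(z)e_\rho\exp(\mathsf u_\rho/z)$ solve
\begin{equation}\label{qde}
z\,\partial_\omega\Psi=\omega\star\Psi .
\end{equation}
These conditions determine $R(z)e_\rho$ up to a factor $\exp(\sum_h c_{\rho,h}z^{2h-1})$, with constant $c_{\rho,h}$.

The constants do not affect genus 0. Suppose $h$ is minimal with some $c_{\rho,h}\neq0$. By Mumford's formula, the degree $2h-1$ part of $\Omega_{h,1}(\omega)$ then changes by a nonzero multiple of
\begin{equation}\label{amb}
\lambda_h\lambda_{h-1}\sum_\rho c_{\rho,h}\,\nu_\rho^{2-2h}\,\omega_\rho .
\end{equation}

For $\cS$ at $x=0$, the class $1_\gamma$ multiplies as $t_1^{\theta_\gamma}t_2^{1-\theta_\gamma}$ times the class sum in the group algebra. The idempotents are therefore indexed by irreducible representations, and $\nu_\rho$ is proportional to $\dim\rho$. By Tseng's formula \cite{Ts}, $R(z)^{-1}1_\gamma=r_\gamma(z)1_\gamma$, where
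\begin{equation}\label{tseng}
\log r_\gamma(z)=\sum_{j\text{ odd}}\frac{B_{j+1}(\theta_\gamma)}{j(j+1)}\,(t_1^{-j}+t_2^{-j})\,z^j+\text{even terms}.
\end{equation}
The even terms vanish if $t_1=t_2$ or $\gamma=1$.

Let $\partial_\gamma$ be the derivative along $1_\gamma$. The first order part of \eqref{qde} gives, at $x=0$,
\begin{equation}\label{jet}
\partial_\gamma e_\rho=[1_\gamma\star,R_1]\,e_\rho,\qquad
\partial_\gamma\log\nu_\rho=b_\gamma\,(1_\gamma)_\rho ,
\end{equation}
where $b_\gamma=\frac12\theta_\gamma(1-\theta_\gamma)(t_1^{-1}+t_2^{-1})$ is the difference of the eigenvalues of $R_1$ on $1_\gamma$ and $1$.

\subsection{The axis}
For $t_1=t_2$, the quantum product of $S$ is computed in \cite{BG}. After expanding the cotangent in partial fractions, it reads
\begin{equation}\label{bg}
(\omega_1\star\omega_2,\omega_3)=\hbar\sum_\alpha
\frac{(\nabla\alpha,\omega_1)(\nabla\alpha,\omega_2)(\nabla\alpha,\omega_3)}{\alpha(x)},\qquad\omega_j\in\fh .
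\end{equation}
The sum is over real roots up to sign, taken symmetrically along each string $\alpha+\Z\delta$. The product is equivariant for the affine Weyl group. In type $A$ with $t_1\ne t_2$, one adds $t_1-t_2$ times a constant $W$-invariant cubic form.

For cyclic $G$, the genus 0 part of Proposition \ref{crc} is proven in \cite{CCIT}. Let $G$ be non-abelian, and set $t_1=t_2=1$. We identify $H$ with the class functions, so the characters $\chi_\rho$ form an orthonormal basis.

Let $\iota=-1\in G$, and let $J$ be translation by $\iota$. Then $J\chi_\rho=\epsilon_\rho\chi_\rho$, and we call $\rho$ even or odd according to the sign $\epsilon_\rho$. Functions of $\theta$ act on $H$ by pointwise multiplication. The function $\mu=\frac12-2\theta$ anticommutes with $J$.

The {\em axis} is the line $x=\xi\iota$. Only roots with $\chi_\alpha(\iota)\ne0$ contribute to $\iota\star$. The positive ones are the preprojective and preinjective roots of the bipartite McKay quiver \cite{DR}. They are obtained from the simple roots by alternating the even and odd reflections, and so are
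$$\rho\otimes(\Sym^{m-1}V+\Sym^mV),\qquad m\ge0 .$$
Multiply this root by $(-1)^m$, and put $n=(-1)^m(2m+1)$. We find
$$\alpha(\xi\iota)=\frac{2\dim\rho}{|G|}(n\pi+\epsilon_\rho\xi),\qquad
\nabla\alpha=2\sin(n\pi\theta)\,\chi_\rho,\qquad n\equiv1\bmod4 .$$
Summing over $\rho$, the $\fh$-block of $\iota\star$ on the axis is
$$\sum_{n\text{ odd}}\frac{4\sin^2(n\pi\theta)+2\sin(2n\pi\theta)J}{n\pi+\xi}.$$
For $0<\theta<\frac12$, we have the Fourier series
$$\sum_{n\text{ odd}}\frac{e^{2\pi in\theta}}{n\pi+\xi}=\frac{i\,e^{i\mu\xi}}{2\cos(\xi/2)},\qquad
\sum_{n\text{ odd}}\frac1{n\pi+\xi}=-\frac12\tan\frac\xi2 .$$
Hence, on all of $H$,
\begin{equation}\label{axis}
\iota\star=\frac{\sin\mu\xi+\cos(\mu\xi)J-\sin\frac\xi2}{\cos\frac\xi2}
=e^{\xi\mu J/2}\;\frac{J-\sin\frac\xi2}{\cos\frac\xi2}\;e^{-\xi\mu J/2}.
\end{equation}

\subsection{Genus 0}\label{gzero}
On the real alcove $\{\rho(x)>0\text{ for all }\rho\}$, the product \eqref{bg} is real and the pairing is positive definite. The product is therefore semisimple there. The alcove contains the segment $|\xi|<\pi$ of the axis.

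The walls through $x_-=-\pi\iota$ are those of the even simple roots, which are mutually orthogonal. Fix an even $\rho$, and let $\omega=\rho(x)\nabla\rho$. Then $\omega\star$ is holomorphic at $x_-$, and along the wall of $\rho$ it is a nonzero multiple of the projection onto $\nabla\rho$. Its simple nonzero eigenvalue singles out an idempotent, which we call {\em attached to the wall}.

Let $\sum\Psi_jz^j\exp(\mathsf u/z)$ be the corresponding formal solution of \eqref{qde}. The recursion
$$(\omega\star-\partial_\omega\mathsf u)\Psi_j=\partial_\omega\Psi_{j-1},\qquad(\Psi_0,d\Psi_j)=0$$
shows that each $\Psi_j$ is holomorphic at $x_-$, with value in $\C\nabla\rho$.

On the axis, a formal solution with this exponent and with coefficients holomorphic at $x_-$ is determined by its value at $x_-$. Indeed, a leading term of order $n>0$ in $\xi+\pi$ would make $nz$ an eigenvalue of a matrix independent of $z$.

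We now exhibit such a solution. Put $\varphi=(\xi+\pi)/2$ and $D=\cos y-\cos\varphi$, and let
$$A=\sin\frac\varphi2\int_{-\varphi}^{\varphi}D^{\frac2z-1}\cos\mu y\,\cos\frac y2\,dy,\qquad
B=-\cos\frac\varphi2\int_{-\varphi}^{\varphi}D^{\frac2z-1}\sin\mu y\,\sin\frac y2\,dy .$$
Integration by parts gives, for small $z>0$,
$$\partial_\varphi A-\mu B=\frac2z\cot\frac\varphi2\,A,\qquad
\partial_\varphi B+\mu A=-\frac2z\tan\frac\varphi2\,B .$$
By \eqref{axis}, $\Psi=e^{\xi\mu J/2}(A+B)\chi_\rho$ solves \eqref{qde} on the axis.

Substitute $\sin\frac y2=y'\sin\frac\varphi2$. After removal of the factor $(2\sin^2\frac\varphi2)^{2/z}$, the Laplace expansion of $\Psi$ as $z\to0$ has coefficients holomorphic at $\varphi=0$. Its value there is proportional to
$$e^{-\pi\mu J/2}\chi_\rho=\sqrt2\sin(\pi\theta)\chi_\rho=\nabla\rho/\sqrt2 .$$
So this expansion is the formal solution attached to the wall of $\rho$, up to a scalar depending only on $z$.

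At $\xi=0$, Cauchy's beta integral gives
$$\sqrt2\,\Psi=\chi_\rho\int_{-\pi/2}^{\pi/2}(\cos y)^{\frac2z-1}\cos\big((1-2\theta)y\big)\,dy
=\frac{2^{1-\frac2z}\,\pi\,\Gamma(\frac2z)\,\chi_\rho}{\Gamma(\frac1z+\theta)\,\Gamma(\frac1z+1-\theta)} .$$
By Stirling's series and \eqref{tseng}, the expansion is a scalar multiple of the function $\gamma\mapsto\chi_\rho(\gamma)/r_\gamma(z)$. Odd $\rho$ are treated by the symmetry $(\xi,J)\mapsto(-\xi,-J)$.

Thus $S$ and $\cS$ have the same idempotents at $x=0$, and the same $R$-matrix up to the constants $c_{\rho,h}$. Their genus 0 theories agree. We have also shown that, on the alcove, $e_\rho$ is attached to the wall of $\rho$.

\subsection{Proof of Proposition \ref{crc}}\label{high}
Let $G$ be arbitrary. Nonconstant maps to $S$ contribute polynomials in $t$ divisible by $\hbar$. By dimension, they do not affect the degree $2h-1$ part of $\Omega^S_{h,1}$. Hence $\Omega^S$ satisfies
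\begin{equation}\label{norm}
\big[\Omega_{h,1}(\omega)\big]_{2h-1}=-\hbar\,(\omega,1)\,\lambda_h\lambda_{h-1}.
\end{equation}
By \eqref{amb}, this determines the diagonal of $R_{2h-1}$ recursively. Equation \eqref{qde} and unitarity determine the other entries. So $R$ is given by universal algebraic expressions in the quantum product and its derivatives. It follows that $\Omega^S$ has a single-valued continuation to the semisimple locus, which shares all symmetries of the product.

Near $x=0$, the theories $\Omega^S$ and $\Omega^x$ differ by constants $c_{\rho,h}$. We show inductively that these vanish. For a nontrivial $G$-cover of a genus $h$ curve with $m$ branch points, $-R\pi_*f^*V$ is a vector bundle of rank $2h-2+m$. Therefore $\Omega^x$ satisfies \eqref{norm} for $\omega=1$ and all $x$.

For $h=m=1$, the dual of this line bundle is an isotropic line in the rank 2 orthogonal bundle $(H^1_{dR}\otimes V)^G$ of the cover. It is preserved by the Gauss-Manin connection, whose residues are nilpotent, so it has degree 0. Thus \eqref{norm} holds for $h=1$, $x=0$, and all $\omega$. We conclude that $c_{\rho,1}=0$.

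For $h\ge2$, we have $\sum_\rho c_{\rho,h}\nu_\rho^{2-2h}=0$ identically in $x$. By \eqref{jet}, the value and first derivatives at $0$ give $\sum_\rho c_{\rho,h}\nu_\rho^{2-2h}\omega_\rho=0$ for all $\omega\in H$. Hence $c_{\rho,h}=0$. \qed

\section{The operator $\MM$}

\subsection{The resolution}\label{res}
A linear function $v$ on $R(G)$ defines a vector field by $\partial_v\sq^\alpha=v(\alpha)\sq^\alpha$. It also defines a divisor class $\sum v(\rho)c_1(F_\rho)$ on $Y$, again denoted by $v$. Consider the operator-valued 1-form
\begin{equation}\label{M}
\MM(\partial_v)=v\cup\ -\ \frac{\hbar d}2\,v(\delta)+\hbar\sum_\alpha L_\alpha\,\partial_v\log(1-\sq^\alpha).
\end{equation}
The sum is over $\alpha=m\delta$ with $m\ge1$, and over $\alpha=m\delta+\bar\alpha$ with $m\in\Z$ and $\bar\alpha$ a positive finite root.

The operator $L_{m\delta}$ is $m$ times the number of parts of size $m$. For a real root, $L_\alpha$ is the normally ordered product $:\!e_{-\bar\alpha}(m)e_{\bar\alpha}(-m)\!:$ of root vectors in the basic representation of the affine Lie algebra. These operators are $W$-equivariant and satisfy $L_{-\alpha}=L_\alpha$. All $L_\alpha$ have integer eigenvalues, and only finitely many are nonzero on $\cF_d$.

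We use the following results of Maulik and Oblomkov.
\begin{enumerate}
\item[(a)] Quantum multiplication by $v$ on $Y$ is $\MM(\partial_v)-\hbar d\,\partial_v\log\sin\frac u2$.
\item[(b)] The Gromov-Witten tube $S\times\Pp$ with the insertion $\tau_0(\omega\otimes\pt)$, for $\omega\in\fh$, is $\MM(\partial_\omega)$. With the insertion $\tau_1(1\otimes\pt)$, it is $\MM(u\partial_u)-\hbar d$.
\end{enumerate}
For type $A$, see \cite[Section 2]{MO} and \cite[Section 4]{Ma}. For types $D$ and $E$, (a) is proven in \cite[Section 7.3]{MO} by Bryan's deformation to $A_1$. The same deformation \cite[Section 2]{Ma} reduces the terms of (b) with nonzero class in $S$ to $A_1$. The terms of class $0$ are, on both sides, universal expressions in the Nakajima operators and the Chern classes of $S$. They agree because they agree for $\C^2$.

\subsection{The orbifold}\label{orb}
The level 0 theory of $\cS\times C$ is obtained by integrating $\Omega^x$ over relative stable maps to $C$. We define descendents using the cotangent lines on the latter space, where the markings carrying $x$ have been forgotten. The product formula \cite{LQ} expresses the theory of $S\times C$ through $\Omega^S$ in the same way. By Proposition \ref{crc}, statement (b) holds for $\cS\times\Pp$.

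In particular, the substitution $u\mapsto-u$ acts on $\MM$ as conjugation by $(-1)^{\ell}$, where $\ell$ counts parts.

Consider a connected invariant of a cap, of degree $d'$ and with $\ell_0$ relative conditions of weight $1$, the others being twisted. By Riemann-Roch, its degree in the equivariant parameters is
\begin{equation}\label{deg}
-\ell_0-d'(k+1).
\end{equation}
In level 0, nontrivial $G$-covers contribute polynomials, and hence contribute 0. The trivial covers are computed in \cite{BP}. So the level 0 cap is the unit $1\in H_T^*(Y)$.

Let $\mathcal A$ be the level 0 Gromov-Witten algebra. Its structure constants are power series in $u$ and $x$, and the exponent of $u$ is the cohomological degree of $\Omega^x$. At $u=0$ they are Hurwitz numbers, with a genus $h$ component of color $\rho$ weighted by $\nu_\rho^{2-2h}$.

After extension of scalars, $\mathcal A$ therefore has a basis of idempotents $\epsilon_\vl$, which are power series in $u$ and $x$. They are indexed by multipartitions $\vl=(\lambda^\rho)$ of $d$. At $u=0$, $\epsilon_\vl$ is a polynomial with constant coefficients in the elements
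\begin{equation}\label{schur}
\nu_\rho^m\,p_m(e_\rho),
\end{equation}
of weight $|\lambda^\rho|$ in the color $\rho$. Up to constant rescalings, it is a product of Schur functions.

\section{Generation}

\subsection{Summary}
Let $\MM_\vl$ be the eigenvalue of $\MM$ on $\epsilon_\vl$.

\begin{Proposition}\label{gen}
The 1-forms $\MM_\vl$ are pairwise distinct.
\end{Proposition}

Consequently the operators $\MM(\partial_v)$ generate $\mathcal A$, and an operator which commutes with them is determined by its value on $1$. Cyclicity of $1$ is a property of matrices of rational functions, so it does not depend on where they are expanded.

\subsection{Eigenvalues}
Let $\mathbf f_n(\lambda)=\mathbf p_{n+1}(\lambda)/(n+1)!$, where $\mathbf p_j$ is the regularized sum $\sum_i(\lambda_i-i+\frac12)^j$ of \cite{OPV}. The functions $\mathbf f_0,\mathbf f_1,\dots$ separate partitions.

\begin{Lemma}\label{eig}
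The eigenvalue of $\tau_l(\omega\otimes\pt)$ on $\epsilon_\vl$ is
$$\sum_{n\ge l}u^n\Big(\sum_\rho c^{\,l}_{n,\rho}(\omega)\,\mathbf f_n(\lambda^\rho)+P_n\Big),$$
where $P_n$ is a polynomial in the $\mathbf f_j(\lambda^\rho)$ with $j<n$. With $T_\rho(z)=z-z(R^{-1}(z)1)_\rho$,
$$c^{\,l}_{n,\rho}(\omega)=\nu_\rho^{-n}\sum_{m\ge0}\frac1{m!}\int_{\Mbar_{0,n+3+m}}\psi_1^l\,\big(R^{-1}(\psi_1)\omega\big)_\rho\prod_{j=2}^{m+1}T_\rho(\psi_j).$$
\end{Lemma}

\begin{proof}
Let $E$ be an elliptic curve. Insert $\exp\big(\sum\mathsf t_{l,\omega}u^{-l}\tau_l(\omega\otimes\pt)\big)$ in the degree $d$ theory of $\cS\times E$, for a large finite set of variables $\mathsf t$. By degeneration, the result is the sum over $\vl$ of the exponentials of the eigenvalues. We may allow collapsed components, since they shift each eigenvalue by a term independent of $\vl$.

As $E$ contains no rational curves, its descendents are ancestors. Substitute the graph sum for $\Omega^x$. We obtain products over $\rho$ of disconnected invariants of $E$, weighted by $\nu_\rho^{2-2h}$. Legs carry the point class, edges carry the diagonal, and translation markings carry $\tau_j(1)$ with $j\ge2$.

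These invariants are evaluated by Theorems 1--3 of \cite{OPV}. A stationary invariant is a sum over partitions in which $\tau_j(\pt)$ becomes $\mathbf f_j$. Any other invariant reduces to stationary ones by two moves:
\begin{enumerate}
\item[(i)] $\tau_j(a)$ and $\tau_{j'}(a')$ merge into a universal multiple of $\tau_{j+j'-1}(aa')$, where $\tau_{-1}=0$;
\item[(ii)] three primary insertions with product $\pt$ are deleted.
\end{enumerate}
The total coefficient for merging $\tau_{j_0}(\pt)\tau_{j_1}(1)\cdots\tau_{j_m}(1)$ is the multinomial coefficient $\binom{j_0+\dots+j_m}{j_0,\dots,j_m}$.

At each order in $u$, the result is a sum over $\vl$ of polynomials in $\mathsf t$ times
$$\exp\Big(\sum\mathsf t_{l,\omega}\sum_\rho\omega_\rho\nu_\rho^{-l}\mathbf f_l(\lambda^\rho)\Big).$$
These exponentials are linearly independent over polynomials. So the two evaluations agree for each $\vl$ separately. Taking the part linear in $\mathsf t$, the eigenvalue is obtained by applying the moves to the graph sum with a single leg.

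Consider a term of order $u^n$ with $e$ edges. It has $2e+1$ insertions other than translations, and the sum of $j-1$ over all insertions $\tau_j$ is $n-3e-1$. The moves group the insertions into $e+1$ blocks with product $\pt$. A block $B$ yields $\mathbf f_{n_B}$, where $n_B-1=\sum_B(j-1)$, or else is deleted, in which case $n_B=-2$. Hence
$$\sum_B(n_B+2)=n+2 .$$
Every block contains an insertion which is not a translation, and a deleted block contains at least three. If $e\ge1$, at least two blocks therefore survive, and the term belongs to $P_n$. The terms with $e=0$ give the stated formula, since genus 0 cotangent line integrals are multinomial coefficients.
\end{proof}

Write $\log r_1(z)=\sum a_jz^j$. Pushing forward the translation markings, we find at $x=0$
\begin{equation}\label{cn}
c^{\,0}_{n,\rho}(1_\gamma)=\nu_\rho^{-n}(1_\gamma)_\rho\,c_n(\gamma),\qquad
c_n(\gamma)=\int_{\Mbar_{0,n+3}}r_\gamma(\psi_1)\,e^{-\sum a_j\kappa_j}.
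\end{equation}

\begin{Lemma}\label{padic}
If $\gamma\ne1$, then $c_n(\gamma)\ne0$ for all $n$.
\end{Lemma}

\begin{proof}
Set $t_1=t_2=1$, $\theta=\theta_\gamma$, and $\beta_j(\theta)=2B_{j+1}(\theta)/(j+1)$ for odd $j$. Genus 0 integrals of $\psi$ and $\kappa$ classes are integers. So $n!\,c_n(\gamma)$ is $\beta_1(\theta)^n$ plus an integral combination of the other monomials of weight $n$ in the $\beta_j(\theta)$ and $\beta_j(0)$, where $\beta_j$ has weight $j$.

Let $p^e$, with $p$ prime and $e\ge1$, exactly divide the order of $\gamma$. Then $\beta_1(\theta)=\theta^2-\theta+\frac16$ has $p$-adic valuation $-2e$, and $\beta_1(0)=\frac16$ has larger valuation. Bernoulli numbers have valuation at least $-1$. So for $j\ge3$, both $\beta_j(\theta)$ and $\beta_j(0)$ have valuation at least
$$-(j+1)e-\ord_p\tfrac{j+1}2>-2ej .$$
The term $\beta_1(\theta)^n$ thus has strictly smallest valuation.
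\end{proof}

\subsection{Proof of Proposition \ref{gen}}
Suppose $\MM_\vl=\MM_{\vl'}$ with $\vl\ne\vl'$. Choose $n$ minimal such that the numbers $\Delta_\rho=\mathbf f_n(\lambda^\rho)-\mathbf f_n(\lambda'^\rho)$ are not all zero. Lemma \ref{eig} gives
\begin{equation}\label{rel}
\sum_\rho\Delta_\rho\,c^{\,0}_{n,\rho}(\omega)=0
\end{equation}
for all $\omega\in\fh$, identically in $x$.

By \eqref{cn} and Lemma \ref{padic}, the functional $\sum\Delta_\rho\nu_\rho^{-n}\omega_\rho$ vanishes on $\fh$ at $x=0$. It is then proportional to $(\omega,1)=\sum\nu_\rho^2\omega_\rho$. So every constant solution of \eqref{rel} satisfies
\begin{equation}\label{dim}
\Delta_\rho=\text{const}\cdot(\dim\rho)^{n+2}.
\end{equation}
Since $|\vl|=|\vl'|$, we must have $n\ge1$.

Let $G$ be non-abelian. The adjacent simple roots $\rho_0$ and $V$ are conjugate, so an element $w$ of the affine Weyl group carries the wall of $\rho_0$ to the wall of $V$. Join $0$ to $w(0)$ by the following path in the semisimple locus: move inside the alcove towards the wall of $V$, follow that wall at a small distance, and then move to $w(0)$ inside the image of the alcove. The idempotent attached to a wall is single-valued near its general locus. By Section \ref{gzero}, $e_V$ therefore continues to $\pm w(e_{\rho_0})$.

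Continue \eqref{rel} along this path and pull back by $w$. By Section \ref{high}, we obtain another solution $\pm\Delta_{\pi(\rho)}$, where $\pi$ is a permutation with $\pi(\rho_0)=V$. By \eqref{dim}, the ratio $\dim\pi(\rho)/\dim\rho$ is constant, and hence equals 1. This is a contradiction.

Let $G$ be cyclic. We use the eigenvalue of $\tau_1(1\otimes\pt)$. By the dilaton equation, at $x=0$,
$$c^{\,1}_{n,\rho}(1)=\nu_\rho^{-n}\,n\,I_{n-1},\qquad I_m=\int_{\Mbar_{0,m+3}}e^{-\sum a_j\kappa_j}.$$
In view of \eqref{dim}, it suffices to prove $I_m\ne0$. We have $I_0=1$. Put $t_1^{-1}=1+\varepsilon$ and $t_2^{-1}=-1$, so that $a_j=\varepsilon B_{j+1}/(j+1)+O(\varepsilon^2)$ for odd $j$. For odd $m$, the coefficient of $\varepsilon$ in $I_m$ is a nonzero multiple of $B_{m+1}$. For even $m>0$, the coefficient of $\varepsilon^2$ is a positive combination of the products $B_{i+1}B_{j+1}$ with $i,j$ odd and $i+j=m$. These all have the same sign. \qed

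\section{The level 0 theory}

\subsection{Flops}
\begin{Proposition}\label{flop}
The isometry $\Phi$ identifies quantum multiplication by $v$ on $X$ and on $Y$, as rational functions.
\end{Proposition}

\begin{proof}
Let $X_\zeta$ be the Nakajima variety of the McKay quiver with dimension vector $d\delta$, framing $\rho_0$, and generic ample class $\zeta$. We assume $\zeta(\delta)>0$. Then $X_\zeta=X$ if all $\zeta(\rho)$ are positive, and $X_\zeta=Y$ if $\zeta(\rho)\gg\zeta(\delta)$ for all $\rho\ne\rho_0$.

All $X_\zeta$ deform over the same space of moment map parameters. Specialization commutes with convolution \cite{CG}, so the maps $\Phi$ identify their cohomologies consistently. They fix the unit, and they fix the classes $v$ up to $H^2_T(\pt)$. Let $X^\circ$ be the common open set of $d$ distinct free orbits. Since $H_T^2(\pt)$ injects into $H_T^2(X^\circ)$, the maps $\Phi$ fix $v$ exactly.

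The 2-point invariants of $X_\zeta$ in a class $\beta\neq0$ are given by $\hbar$ times a Lagrangian correspondence. It is the specialization of the reduced class over a general point of the hyperplane $\beta^\perp$, and vanishes unless $\beta$ is proportional to a root $\alpha$ \cite{BMO,MOk}. Near such a point, the family depends only on the sign of $\zeta(\alpha)$.

The correspondence can therefore be computed on a $W$-translate of the chamber of $Y$. Over $\delta^\perp$, that family is a relative Hilbert scheme, so $\Phi$ respects the Nakajima operators. By (a), the quantum corrections of $X_\zeta$ are given by the operators $L_\alpha$, now summed over the roots with $\zeta(\alpha)>0$.

Move $\zeta$ from $Y$ to $X$ one wall at a time, and assume the claim before a wall $\alpha^\perp$. Here $\alpha=m\delta-\bar\alpha$ with $m\ne0$ and $\bar\alpha\ne0$. If $v(\alpha)=0$, then $v$ is pulled back from the common contraction. Since $\Phi$ is supported over that contraction, it commutes with $v\cup$. Also,
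$$\partial_v\log(1-\sq^\alpha)-\partial_v\log(1-\sq^{-\alpha})=v(\alpha).$$
So quantum multiplication by $v$ changes across the wall by $v(\alpha)K$, for an operator $K$ independent of $q$ and $s$, with $K1=0$.

Both quantum products are commutative, so $K$ commutes with $\MM(\partial_v)$ whenever $v(\alpha)=0$. Choose such a $v$ with $v(\delta)\ne0$. Taking residues where $-q$ is a root of unity, we see that $K$ commutes with every $L_{j\delta}$, and hence with $(-1)^\ell$. By the symmetry $u\mapsto-u$, $K$ also commutes with $\MM(\partial_v)$ whenever $v(m\delta+\bar\alpha)=0$. The two hyperplanes span, so $K$ commutes with $\MM$. By Proposition \ref{gen}, $K=0$.
\end{proof}

\subsection{Proof of Theorem \ref{hilb}}\label{lzero}
Over $X^\circ$, the level 0 moduli spaces of pairs are \'etale locally those of the trivial group. The level 0 cap is a multiple of $1$ by dimension, and so it equals $1$.

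Insert in the level 0 tube the class
\begin{equation}\label{desc}
\sum_\rho v(\rho)\,c_1\big(F_\rho\otimes(\det N)^{-1/2}\big)
\end{equation}
at a point of $\Pp$. By rigidification, the result is $v\cup-\frac{\hbar d}2v(\delta)$ plus $\partial_v$ of the 2-point series of stable quasimaps.

The nonconstant terms of the $I$-function of $X$ are divisible by $\hbar$. By homogeneity, $I=1+\hbar\phi/z+O(z^{-2})$ for a scalar series $\phi$. By quasimap wall-crossing \cite{CK,YZ} and the string equation, the 2-point series of quasimaps and of stable maps differ by $\hbar\phi$ times the identity. Restricting to $X^\circ$, we find $\phi=d\log(1+q)$, as for the trivial group.

By Proposition \ref{flop}, the insertion \eqref{desc} acts as $\MM(\partial_v)$. The algebra of stable pairs, the quantum cohomology of $X$, and $\mathcal A$ thus have the same unit and pairing, and all contain the operators $\MM(\partial_v)$. By Proposition \ref{gen}, the three algebras coincide and have rational structure constants. \qed

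Theorems \ref{rat} and \ref{main} follow in level 0 with trivial monodromy.

\section{The Calabi-Yau caps}

\subsection{Differential equation}
For non-abelian $G$, let $\sigma=(\frac12,\frac12)$. For $G$ cyclic of order $n$, let $\sigma$ be $(\frac1n,1-\frac1n)$ or $(\frac2n,1-\frac2n)$. These elements generate the group of levels. Both entries of $\sigma$ are positive, except in the {\em special case} $n=2$, $\sigma=(1,0)$.

Let $\C^*$ rotate $\Pp$ with tangent weight $z$ at $0$. A tube with fiber weights $t$ at $0$ has weights $t'=t-z(k_1,k_2)$ at $\infty$. In each theory, it defines an operator $\bS$ from the relative conditions at $\infty$ to those at $0$. The level 0 tube and cap remain the identity and the unit, by the same arguments. So opposite levels give inverse operators, and $\bS1$ is the cap.

Multiply the insertions of Sections \ref{res} and \ref{lzero} by the relation $[0]-[\infty]=z$. An insertion over $0$ or $\infty$ lies on a rubber component, which it rigidifies. The definition of the series and the dilaton equation then give, as in \cite[Section 3.3]{MOOP},
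\begin{equation}\label{ode}
z\,d\bS=\MM(t)\,\bS-\bS\,\MM(t')
\end{equation}
in both theories. The term $\hbar d$ in (b) accounts for the factor $u^{dk}$ in $\mathsf{GW}$.

\begin{Proposition}\label{cap}
In level $-\sigma$, the operator $\bS_{PT}$ is a monomial times a rational function, and $\bS_{PT}=\bS_{GW}$ under \eqref{cov}.
\end{Proposition}

At $z=0$, the operator $\bS$ is multiplication by the cap $\cc=\sum\cc_\vl\epsilon_\vl$. Let $\partial_\sigma$ be the derivative in $t$ along $\sigma$. In level $-\sigma$, the diagonal part of \eqref{ode} at order $z$ is
\begin{equation}\label{diag}
d\cc_\vl=-\cc_\vl\,\partial_\sigma\MM_\vl .
\end{equation}

\subsection{Independence}
Let $\Lambda\subset\cF_d$ be the complex span of the partitions weighted by $\fh$. In the special case, we allow weights in $\fh\oplus\C t_1$.

\begin{Lemma}\label{lag}
In both theories, the cap of level $-\sigma$ has coefficients in $\Lambda$. In particular, it is independent of $z$.
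\end{Lemma}

\begin{proof}
For maps, outside the special case, we have $H^0(f^*N)=0$. The connected invariants are then polynomials, of degree $-\ell_0$ by \eqref{deg}. They are constants, and vanish unless all conditions are twisted. In the special case, trivial covers contribute $t_2^{-1}$ times a polynomial. This adds only constant multiples of the $p_m(t_1)$.

For pairs, the evaluation map to $X$ is proper. By negativity, its image lies over the $\sigma$-fixed locus of $\Sym^d(V/G)$. The preimage of this locus in $X$ is isotropic, and the virtual dimension is $d$. So the cap is a numerical combination of Lagrangian components. The map $\Phi$ preserves such cycles. On $Y$, they are spanned by the partitions weighted by the exceptional curves of $S$, together with the proper transform of the fixed line in the special case.
\end{proof}

\begin{Lemma}\label{uniq}
The solutions of \eqref{diag} in $u^{-d}\Lambda[[u,x]]$ form a space of dimension at most 1.
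\end{Lemma}

\begin{proof}
The polar part of $\MM$ at $(u,x)=(0,0)$ is the scalar $\hbar d\,du/u$. A solution is therefore determined by the value at $x=0$ of its coefficient $\cc_0(x)$ of $u^{-d}$.

Along $u=0$, we have $\MM_\vl(\partial_\omega)=\sum|\lambda^\rho|\omega_\rho$. By \eqref{schur} and \eqref{diag}, $\cc_0$ is a polynomial, with coefficients independent of $x$, in the elements
$$\big(\nu_\rho e^{-\partial_\sigma\mathsf u_\rho}\big)^m\,p_m(e_\rho).$$
Put $b'_\gamma=\sigma_1\theta_\gamma/t_1+\sigma_2(1-\theta_\gamma)/t_2$. By \eqref{jet}, we have $\partial_\gamma\cc_0=\mathcal D_\gamma\cc_0$ at $x=0$, where $\mathcal D_\gamma$ is the derivation
$$\mathcal D_\gamma\,p_m(\omega)=p_m\Big(m(b_\gamma-b'_\gamma)\,1_\gamma\star\omega+[1_\gamma\star,R_1]\,\omega\Big).$$
Thus $\cc_0(0)$ and all $\mathcal D_\gamma\cc_0(0)$ lie in $\Lambda$.

Outside the special case, the terms containing some $p_m(1)$ give
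$$\sum_m\big((m+1)b_\gamma-mb'_\gamma\big)\,p_m(1)\,\frac{\partial\cc_0(0)}{\partial p_m(1_{\gamma^{-1}})}=0 .$$
For non-abelian $G$, the coefficient is proportional to $(m+1)\theta_\gamma(1-\theta_\gamma)-\frac m2$. It vanishes only if $m=1$ and $\gamma=\iota$. For cyclic $G$, it vanishes only if
$$(m+1)(1-\theta_\gamma)=2m\sigma_1,\qquad(m+1)\theta_\gamma=2m\sigma_2 ,$$
which forces $m=1$ and $\theta_\gamma=\sigma_2$. In both cases, $\cc_0(0)$ is a multiple of the $d$th power of one specified variable.

In the special case, let $P_m=p_m(t_1)$ and $Q_m=p_m(1_{-1})$. The coefficients of $t_1/t_2$ and $t_2/t_1$ in $\mathcal D_{-1}$ are proportional to
$$\sum_m(m-1)\,Q_m\frac{\partial}{\partial P_m},\qquad\sum_m(3m-1)\,P_m\frac{\partial}{\partial Q_m}.$$
Both annihilate $\cc_0(0)$. The numbers $(m-1)(3m-1)$ are distinct, so iterated commutators separate the summands. Hence $\cc_0(0)$ is a multiple of $P_1^d$.
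\end{proof}

\subsection{Rationality}
In level $-\sigma$, the evaluation maps of the tube are proper. So $\bS_{PT}$ is polynomial in $t$ and $z$, of bounded degree. Up to a monomial, its coefficients are power series in the $\sq^\rho$.

Let $\mathcal U$ be the complement in the torus of the hypersurfaces $\sq^\alpha=1$ occurring in \eqref{M}. Equation \eqref{ode} has logarithmic poles. By interpolation in $t$ and $z$, the coefficients of $\bS_{PT}$ converge, and continue to multivalued functions of moderate growth on $\mathcal U$.

Near $(u,x)=(0,0)$, every branch is $u^{-d}$ times a holomorphic function. By Lemmas \ref{lag} and \ref{uniq}, on each branch there is a number $c_d\neq0$ for which $\bS_{PT}-c_d\bS_{GW}$ annihilates $1$. By \eqref{ode}, the lowest order term in $z$ of this difference commutes with $\MM$. Proposition \ref{gen} then yields
\begin{equation}\label{prop}
\bS_{PT}=c_d\,\bS_{GW}.
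\end{equation}

In particular, monodromy acts on $\bS_{PT}$ by numbers. If $\hbar/z$ is an integer, the residues of \eqref{ode} along $\sq^\alpha=1$ have integer eigenvalues, so the local monodromy is unipotent. The monodromy of $\bS_{PT}$ around these hypersurfaces is therefore trivial. Hence $\bS_{PT}$ is a monomial times a rational function.

We now take the branch given by \eqref{cov}. It remains to prove $c_d=1$.

\subsection{General points}
Consider the cap of the opposite level $\sigma$. Let $\sw_d$ be the coefficient of the unit in its Nakajima expansion, specialized to $t=0$.

For pairs, this specialization exists. Indeed, the remaining torus acts trivially on the fiber over $0$, and an invariant section of the $\Sym^d(V/G)$-bundle is determined by its value at $0$. The fixed locus is thus proper over $X$, and $\sw_d^{PT}$ may be computed over a general point of $X$. By \eqref{prop}, $\sw_d^{GW}=c_d\sw_d^{PT}$.

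The cocharacter $\sigma$ fixes a curve in $S$ with normal weight 1, and general points flow to general points of this curve. It is the curve of the trivalent node if $G$ is non-abelian, and a toric divisor if $G$ is cyclic.

The invariant sections of the $S$-bundle through $d$ general points over $0$ are therefore disjoint. Each has normal bundle $\cO\oplus\cO(1)$. Each has class $\beta$, where $-\beta$ is the fundamental weight of the fixed curve. In the special case, that curve is not compact and $\beta=0$.

\begin{Lemma}\label{lead}
We have
$$\sw_d^{PT}=\Big(\frac{2i\sin(u/2)}z\,s^\beta\Big)^d\,\Theta_d(q,s),$$
where $\Theta_d$ involves only nonnegative powers of the $s_\rho$, and $\Theta_d(q,0)=1$.
\end{Lemma}

\begin{proof}
Let $\zeta$ satisfy $\zeta(\delta)=0$ and $\zeta(\rho)>0$ for $\rho\ne\rho_0$. The corresponding quotient is $\Sym^dS$. A fixed quasimap through the general point is generically $\zeta$-semistable on each component, and it induces the union of our $d$ sections. Its $\zeta$-degree is thus at least $\zeta(d\beta)$, with equality exactly when it is $\zeta$-semistable everywhere. Varying $\zeta$ proves the first claim.

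In the case of equality, the quasimap is a stable pair on the $S$-bundle supported on the $d$ disjoint sections. The contribution is the $d$th power of the degree 1 cap of level $(1,0)$ for the trivial group, with a point condition. By \cite{OP,MPT}, that cap is $-(-q)^{-1/2}(1+q)/z$.
\end{proof}

For maps, a connected component of degree $d'$ and genus $h$ contributes to $\sw_d^{GW}$ at order $u^{2h-2+3d'}$. This exponent exceeds $d'$ unless $d'=1$ and $h=0$. Hence, for a series $f(x)$ independent of $d$,
$$\sw_d^{GW}=\Big(\frac{iu}z\,f(x)\Big)^d+O(u^{d+1}).$$

The function $\Theta_d$ is rational, and it is regular on $\mathcal U$ by \eqref{ode}. The factors $1-\sq^\alpha$ in \eqref{M} involve only nonnegative powers of $s$. Clearing denominators in Lemma \ref{lead} shows that $\Theta_d$ has no pole along $s_\rho=0$ and restricts to $1$ on $s=0$. The last display excludes a pole along $q=-1$. So $\Theta_d$ is regular at $(q,s)=(-1,0)$, with value 1. Since
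$$c_d\,s^{d\beta}\,\Theta_d(-1,s)=f(x)^d ,$$
we conclude that $c_d=c_1^d$.

\subsection{Degree 1}
Let $\tilde f=s^\beta\,\Theta_1(-1,s)$, so that $f=c_1\tilde f$. Let $\Psi$ be the row of the level $\sigma$ tube which gives the coefficient of the unit, at $t=0$ and to leading order in $u$. We normalize it by $\Psi(1)=f$. By \eqref{ode},
\begin{equation}\label{row}
z\,\partial_\omega\Psi=-\Psi\circ(\omega\star)\big|_{t=-z\sigma}.
\end{equation}

At $x=0$, only one lift of $\Pp$ to the gerbe contributes to $\Psi$. It is untwisted at $0$ and has a central monodromy $\gamma_0$ at $\infty$. Sections of $N$ over it are freely determined by their value at $0$, and there are no obstructions. So the normalized invariant is $-iu$, which means $\Psi(1_\gamma)=-z\,\delta_{\gamma,\gamma_0}$. Outside the special case, we obtain
$$f(0)=0,\qquad df(0)=dx_{\gamma_0}.$$
In the special case there is one further section, of weight $-z$, and $f(0)=1$.

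The exponents of \eqref{row} along a wall are $0$ and $2$. So $\tilde f$ is a finite sum of monomials. The group $W$ preserves $\Lambda$ and the quantum product of $S$. By Lemma \ref{uniq} and the proof of \eqref{prop}, $W$ acts on $\tilde f$ by a character.

By Lemma \ref{lead}, the exponents of $\tilde f$ then lie in the convex hull of $W\beta$. In the special case, $\tilde f=1$ and so $c_1=1$. Otherwise the character is trivial: either a reflection fixes $\beta$, or $|G|=2$ and the vanishing of $\tilde f$ at $x=0$ excludes the sign. So each element of $W\beta$ occurs in $\tilde f$ with coefficient 1.

Let $G$ be cyclic of order $n$, with irreducible characters $\chi^l$. The weight $\beta$ is minuscule. Hence $\tilde f$ is an elementary symmetric function of $y_1,\dots,y_n$, where $y_{l+1}/y_l=s_{\chi^l}$ and $\sum\log y_l=0$. Suppose $\chi(\gamma^{-1})=e^{2\pi im/n}$ with $0<m<n$. At $x=0$, we have
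$$-y_l=e^{2\pi i(l-\frac12)/n},\qquad\partial_\gamma\log y_l=\frac{(-y_l)^m}n .$$
It follows that $\prod(1+y_l\tau)=1+\tau^n$ and $\partial_\gamma\prod(1+y_l\tau)=\tau^{n-m}$. So $d\tilde f(0)=dx_\gamma$ for a single $\gamma$, and $c_1=1$.

Let $G$ be non-abelian. By \eqref{axis} and \eqref{row}, the restriction of $f$ to the axis satisfies
$$f''+\tan\frac\xi2\,f'=\frac f4 .$$
The initial conditions give $f=2\sin\frac\xi2$. The element $\beta'=\frac12\sum_{\rho\text{ odd}}(\dim\rho)\rho$ has $\beta'(x)=(\pi-x_\iota)/2$. So on the axis,
$$f=s^{\beta'}+s^{-\beta'}.$$
In the Cartan form, $\beta'$ has square length $|G|/4$. So does the fundamental weight $-\beta$ of the trivalent node. By the Cauchy-Schwarz inequality, the only exponent of $\tilde f$ which can contribute to $e^{-i\xi/2}$ is $\beta'$ itself. It must occur, and it has maximal length, so it lies in $W\beta$. Its coefficient is 1, and again $c_1=1$.

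The proof of Proposition \ref{cap} is complete. \qed

\subsection{Proofs of Theorems \ref{rat} and \ref{main}}
If the monodromy is trivial, $N$ degenerates to level 0 pieces and tubes of level $\pm\sigma$. Both Theorems then follow from Section \ref{lzero} and Proposition \ref{cap}.

Suppose the monodromy $\pi_1(C)\to\Gamma\subset\Sigma_3$ is nontrivial. Some handle of $C$ has cyclic monodromy. For $g=1$ this is automatic, and for $g\ge2$ we choose a handle on which the sign character is trivial. Such a handle contains a nonseparating simple loop with trivial monodromy.

Pinch this loop. The $\Gamma$-cover extends to an \'etale cover of the nodal curve, so $N$ extends by Section \ref{gerby}. The two degeneration formulas glue through the same element of $\Gamma$, since $\Phi$ is $\Gamma$-equivariant. By induction on $g$, both series are the same contraction of genus 0 series, restricted to the monodromy invariant variables.

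Up to a monomial and a power of $1+q$, each genus 0 series is a rational function with power series expansions at the origin of the coordinates $\sq^\rho$ and at $(u,x)=(0,0)$. It is therefore regular at both points. The invariant locus is a linear subspace containing both, so rationality and the equality of the two theories survive the restriction. \qed

\end{document}
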